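\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ep}{\varepsilon}
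\newcommand{\one}{\mathbf{1}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Four}{\mathrm{Four}}
\newcommand{\Sm}{\mathrm{Sm}}
\DeclareMathOperator{\across}{across}
\DeclareMathOperator{\around}{around}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sys}{sys}

\begin{document}
\title{Analyticity of the dimension of Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hausdorff dimension $d_\gamma$ of the $\gamma$-Liouville quantum gravity metric is known only for $\gamma=\sqrt{8/3}$. We prove that it is a real analytic function of $\gamma\in(0,2)$. This excludes a phase transition left open by Ding and Gwynne, and shows that Watabiki's formula for $d_\gamma$ fails outside a discrete set of parameters. Starting from the strong confluence of geodesics, we obtain a spectral gap for the operator which records how an alteration of the field in a small ball affects distances far away. A convergent renormalisation group expansion around the metric then allows us to vary the parameter in a complex neighbourhood.
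\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
For $\gamma\in(0,2)$, $\gamma$-Liouville quantum gravity (LQG) is the random geometry obtained by weighting the Euclidean area element by $e^{\gamma h}$, where $h$ is a Gaussian free field (GFF). It is the continuum model for large random planar maps, with $\gamma$ recording the statistical mechanics model that the map carries. Its distance function $D_h$ was constructed in \cite{DDDF20,GM21}. The basic exponent of the theory is the Hausdorff dimension $d_\gamma$ of this metric \cite{DG20,GP22}. It governs the volume growth of the corresponding planar maps, and it enters the definition of $D_h$, whose length element is formally $e^{\xi h}|dz|$ with $\xi=\gamma/d_\gamma$.

Determining $d_\gamma$ is a central open problem of the subject (see \cite{DDG21}), and the only known value is $d_{\sqrt{8/3}}=4$. Watabiki \cite{Wat93} predicted the formula
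\[
d^{\mathrm{Wat}}_\gamma=1+\frac{\gamma^2}{4}+\frac14\sqrt{(4+\gamma^2)^2+16\gamma^2},
\]
which Ding and Goswami \cite{DGo19} showed to be wrong for small $\gamma$. For general $\gamma$ there are upper and lower bounds \cite{DG20,GP19,CC26}. Ding and Gwynne \cite{DG20} proved that $d_\gamma$ is strictly increasing and locally Lipschitz. They also pointed out \cite[Section 1.3]{DG20} that Watabiki's formula might still be correct above some threshold $\gamma_*$, in which case $d_\gamma$ would fail to be analytic. In this paper, we show that no transition of any order takes place in the subcritical range.

\subsection{Main results}
By \cite[Theorem 1.2, Proposition 1.7]{DG20}, the map $\gamma\mapsto\xi$ is an increasing homeomorphism from $(0,2)$ onto an interval $(0,\xi_c)$. We may thus regard $Q=2/\gamma+\gamma/2$ as a function $Q(\xi)$. The quantity $1-\xi Q(\xi)$ is the distance exponent of Liouville first passage percolation \cite[Theorem 1.5]{DG20}.

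\begin{theorem}\label{thm:main}
The function $\gamma\mapsto d_\gamma$ is real analytic on $(0,2)$, and the function $\xi\mapsto Q(\xi)$ is real analytic on $(0,\xi_c)$.
\end{theorem}

Consequently, an analytic formula for $d_\gamma$ is either correct for all $\gamma\in(0,2)$ or correct only on a discrete set. Since $d_\gamma>d_\gamma^{\mathrm{Wat}}$ for all small $\gamma$ by \cite{DGo19} (see \cite[Section 1.3]{DG20}), we obtain the following.

\begin{corollary}
For each $\ep>0$, the equality $d_\gamma=d_\gamma^{\mathrm{Wat}}$ holds for only finitely many $\gamma\in(0,2-\ep]$.
\end{corollary}

We do not obtain a formula for $d_\gamma$, and we make no claim at the endpoints $\gamma=0$ and $\gamma=2$.

\subsection{Context and proof outline}
Changing $\xi$ amounts to changing the variance of $h$, and fields with different variances have mutually singular laws. Known comparisons between two parameters \cite{DG20,GP19,CC26} use a geodesic for one of them as a test path for the other, and this yields Lipschitz bounds. Derivatives of high order involve the joint response of the metric to many alterations of the field, each of which may reroute a geodesic. We first study a single alteration in a strong norm, and then combine alterations by renormalisation.

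Suppose that the law of $h$ is altered in a ball of radius $\ep$. There are of order $\ep^{-2}$ such balls in a unit square, so we need to know the effect on macroscopic distances up to an error $o(\ep^2)$ in total variation. This is much smaller than the probability that a geodesic visits the ball. We encode the effect by a transfer operator $T$ for a change of scale by a factor of two, and show in Section \ref{sec:transfer} that its essential spectral radius is less than $1/4$. If geodesics reach the ball along at most three arms, then the fluctuations of the lengths of the arms smooth out whatever happened inside. Information can survive unsmoothed only if geodesics branch near the ball and there is also a fourth arm. Branch points are locally finite, so branching has probability $\ep^{2+o(1)}$, and the fourth arm costs a further power of $\ep$. The geometric input here is the strong confluence theorem of Bhatia and Kavvadias \cite{BK25}. The count of branch points is in the spirit of Burton and Keane \cite{BuK89}, and the passage to the spectrum is a form of Doeblin's classical argument.

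In Section \ref{sec:leading} we identify the spectrum of modulus at least $1/4$. Apart from terms already visible in the GFF, it corresponds to local ways of measuring the length of a geodesic, and we show that these are all proportional to the $D_h$-length. This is a zero-one law for additive statistics of geodesics. Bhatia and Kavvadias \cite{BK26} recently proved zero-one laws for extremal statistics by planting short typical geodesics along a long one, following \cite{MQ20,BK25} and the rerouting technique of \cite{GM21}. They noted that their method does not reach averaged statistics, as the planted pieces may carry a vanishing fraction of the length. We use their planting idea in a form which keeps track of this fraction.

In Section \ref{sec:proof} we change the variance of the field at scales between $1$ and $N$ on a torus of side $N$, and study the shortest non-contractible loop. The polymer formalism and the large field weights are those of Brydges and Yau \cite{BY90} (see also \cite{Bry09}). In place of integrating out a fluctuation field, we take conditional expectations given the distances seen from outside a ball. The spectral gap makes this step a contraction except in one direction, the stiffness of the field, and that direction is controlled by an exact Gaussian determinant.

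\subsection{Notation}
We write $B_r(z)$ and $\A_{r,r'}(z)$ for open Euclidean discs and annuli, and omit the centre when it is $0$. A \emph{crossing} of an annulus is a path which joins its boundary circles and otherwise lies in the annulus. Fields are viewed modulo an additive constant unless a normalisation is named, and ``determined by $h|_U$'' is meant in this sense. A \emph{functional} is a complex random variable determined by $h$. For a functional $K$, we set
\[
K_{\ep,x}(h)=K(h(x+\ep\,\cdot)),\qquad K_\ep=K_{\ep,0}.
\]
All $\sigma$-algebras are completed. The positive constants $c,C$ may depend on $\gamma$ and change from line to line.

We fix a countable family $g_1,g_2,\dots$ in $C_c^\infty(\CC)$, closed under rational linear combinations, whose members we call \emph{bump functions}. We require that for every open set $O$ and every compact subset of $O$, some member takes values in $[0,1]$, is supported in $O$, and equals $1$ near the compact set.

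\section{Preliminaries}

\subsection{Gaussian free field}
Let $h$ be a whole-plane GFF, with Dirichlet product $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$ and circle averages $h_r(z)$; see \cite{BP} for background. Given the field outside a bounded open set $U$, the field in $U$ is a harmonic function plus an independent zero-boundary GFF. For $g\in C_c^\infty(\CC)$, the laws of $h$ and $h+g$ are equivalent, and the Cameron--Martin formula gives, for $F\geq0$,
\begin{equation}\label{eq:CM}
\EE\big[F(h+g);\,|(h,g)_\nabla|\leq m\big]\leq e^{m+\|g\|_\nabla^2/2}\,\EE[F(h)].
\end{equation}

Let $\cF_r$ be generated by the field outside $\overline{B_r}$. The harmonic part of $h$ in $B_r$ is $\operatorname{Re}\sum_{k\geq1}\alpha_k(r)(z/r)^k$. As functions of $\log r$, the $\alpha_k$ are independent stationary complex Ornstein--Uhlenbeck processes, with correlations $(r/r')^k$ for $r<r'$. Nelson's hypercontractive inequality \cite{Nel73} therefore shows that if $u$ is determined by $h|_{B_r}$ and $\Lambda>1$, then
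\begin{equation}\label{eq:nelson}
\big\|\EE[u\mid\cF_{\Lambda r}]\big\|_{L^q}\leq\|u\|_{L^p}\qquad\text{whenever }q-1\leq\Lambda^2(p-1).
\end{equation}

\begin{lemma}\label{lem:indep}
Suppose that the event $E_j$ is determined by the field in $\A_{r_j,r_j'}$, where $r_{j+1}\geq\Lambda r_j'$. Then $\PP(\bigcap_jE_j)\leq\prod_j\PP(E_j)^{(\Lambda-1)/(\Lambda+1)}$.
\end{lemma}
\begin{proof}
Take $p=1+\Lambda^{-1}$ and $q=1+\Lambda$, and let $w_j=\PP(\bigcap_{i<j}E_i\mid\cF_{r_j})$. By \eqref{eq:nelson} and H\"older's inequality, $\|w_{j+1}\|_{L^q}\leq\|w_j\one_{E_j}\|_{L^p}\leq\|w_j\|_{L^q}\PP(E_j)^{1/p-1/q}$.
\end{proof}

\subsection{The $\gamma$-LQG metric $D_h$}
From now on $\gamma\in(0,2)$ is fixed, so that $Q>2$. By \cite{GM21}, $D_h$ is a geodesic metric inducing the Euclidean topology, and it has the following properties.
\begin{itemize}
\item \emph{Locality.} For open $U$, the internal metric $D_h(\cdot,\cdot;U)$, defined by minimising length over paths in $U$, is a function of the field in $U$ (including its additive constant).
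\item \emph{Weyl scaling.} Almost surely, for all continuous $g$, the metric $D_{h+g}$ is obtained by multiplying the length element of $D_h$ by $e^{\xi g}$.
\item \emph{Coordinate change.} For fixed $x,r$, almost surely $D_h(x+r\,\cdot,x+r\,\cdot)=r^{\xi Q}D_{h(x+r\cdot)}$.
\end{itemize}
For fixed $u\neq v$, there is almost surely a unique geodesic $\Gamma_{u,v}$ \cite{MQ18}, and we write $\mu_{u,v}$ for its length measure. Geodesics from a fixed point to two other fixed points share an initial segment \cite{GM20}.

For an annulus $\A$, let $\across(\A)$ be the distance between its boundary circles, and let $\around(\A)$ be the infimal length of a loop in $\A$ separating them. When $h_1(0)=0$, these have finite moments of all positive and negative orders, and $\EE D_h(0,1)<\infty$ \cite[Theorems 1.8 and 1.9]{DFGPS20}.

\subsection{Strong confluence and consequences}
We use the following result of Bhatia and Kavvadias.

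\begin{proposition}[{\cite[Theorem 2, Proposition 5]{BK25}}]\label{prop:BK}
Almost surely, the following hold for every $D_h$-geodesic $P$. Each segment in the interior of $P$ is the only geodesic between its endpoints. If geodesics $P_n$ converge to $P$ in the Hausdorff sense, then outside any neighbourhood of the endpoints of $P$, they eventually coincide with $P$.
\end{proposition}

A \emph{$U$-geodesic} is a path in $U$ whose length equals the internal distance in $U$ between its endpoints. For a disc or annulus $W$, let $W^+$ be obtained by doubling the outer radius and halving the inner one. A \emph{chord} of $W$ is a $W^+$-geodesic which has its endpoints on $\partial W$ and otherwise lies in $W$. The collection of chords is determined by $h|_{W^+}$.

\begin{lemma}\label{lem:internal}
Almost surely, the following hold for all open $U$ and all discs and annuli $W$.
\begin{enumerate}
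\item Each segment in the interior of a $U$-geodesic is the only $U$-geodesic between its endpoints.
\item If $U$-geodesics converge uniformly to a $U$-geodesic $P$, then they eventually coincide with $P$ outside any neighbourhood of its endpoints.
\item Near each of its interior points $z$, a $U$-geodesic coincides with $\Gamma_{u,v}$ for some rational points $u,v$, which may be taken arbitrarily close to $z$.
\item The chords of $W$ have only finitely many distinct traces on any compact subset of $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider $U$-geodesics of bounded length lying in a compact subset of $U$. Choose an open set $U'$ containing this compact set, with compact closure in $U$. If the bump function $g\geq0$ vanishes on the compact set and is large enough near $\partial U'$, then all these paths are $D_{h+g}$-geodesics. Proposition \ref{prop:BK} holds simultaneously for the countably many fields $h+g$, and this proves (1) and (2). Short segments of a $U$-geodesic are $D_h$-geodesics, so (3) follows by approximating their endpoints by rational points. Finally, chords lie in $\overline W$ and have bounded length. Any sequence of them thus has a uniformly convergent subsequence, along which the traces are eventually constant by (2).
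\end{proof}

The next lemma describes the effect of raising the field on an open set.

\begin{lemma}\label{lem:walls}
Almost surely, the following holds. Let $W$ be a disc or annulus, and let $O$ be open with $\overline O\subset W$. If $W$ is an annulus, assume that a path of finite length in $\overline W\setminus O$ joins its boundary circles. Let $g^{(n)}\geq0$ be bump functions supported in $O$ which tend to infinity locally uniformly on $O$, and let $P_n$ be a chord of $W$ for $h+g^{(n)}$. Then a subsequence of $(P_n)$ converges uniformly to a simple path $P$, which is a $D_h$-shortest path in $W^+\setminus O$. Each interior point $z\notin\overline O$ of $P$ has a neighbourhood in which these $P_n$ eventually coincide with $P$.
\end{lemma}
\begin{proof}
Any two points of $\partial W$ are joined in $W^+\setminus O$ by a path of bounded length, so the $D_{h+g^{(n)}}$-lengths of the $P_n$ are bounded. Parametrise $P_n$ by $D_h$-length and pass to a uniform limit $P$. It avoids $O$, for otherwise $P_n$ would cross a fixed small annulus in $O$ at a cost tending to infinity. Any path in $W^+\setminus O$ with the endpoints of $P$ becomes a competitor to $P_n$ after a change of length $o(1)$ at its ends. By lower semicontinuity of length, $P$ is a shortest path in $W^+\setminus O$ and has unit speed. For the last claim, apply Lemma \ref{lem:internal}(2) in a small disc around $z$ disjoint from $O$.
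\end{proof}

\section{The transfer operator}\label{sec:transfer}

Let $\cB_r$ be the Banach space of functionals $K$ determined by $h|_{B_r}$ for which
\[
\|K\|_r=\big\|\EE[\,|K|\mid\cF_r]\big\|_{L^2}<\infty.
\]
We think of $K\,d\PP$ as an alteration of the law of the field in $B_r$. The norm $\|K\|_r$ decreases with $r$. By \eqref{eq:nelson} and H\"older's inequality, for each $\theta\in(0,1)$ there is a $\Lambda$ such that for $K\in\cB_r$ and $E\in\cF_{\Lambda r}$,
\begin{equation}\label{eq:interp}
\|K\|_{\Lambda r}\leq(\EE|K|)^{1-\theta}\|K\|_r^\theta,\qquad \EE[|K|;E]\leq\PP(E)^{1-\theta}\|K\|_r.
\end{equation}

With the normalisation $h_r(0)=0$, let
\[
Y_r=\Big(h|_{\CC\setminus\overline{B_{r/2}}},\ \big(D_h(u,v;B_r)\big)_{u,v\in\A_{r/2,r}}\Big),\qquad\cG_r=\sigma(Y_r).
\]
By cutting paths into pieces, one sees that $Y_r$ determines the internal distances between points outside $\overline{B_{r/2}}$, in any open set or closed disc containing $B_r$. Hence $\cG_r$ decreases with $r$. By the Markov property, conditional expectation given $\cG_r$ maps $\cB_r$ to itself, and it is a contraction since $\cF_r\subset\cG_r$. We define the contraction $T$ on $\cB_1$ by
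\[
TK=\EE[K_{1/2}\mid\cG_1],\qquad\text{so that}\qquad T^kK=\EE[K_{2^{-k}}\mid\cG_1].
\]
The goal of this section is the following result.

\begin{proposition}\label{prop:qc}
The essential spectral radius of $T$ is strictly less than $1/4$.
\end{proposition}

\subsection{Branch points}
An \emph{$R$-geodesic} is a $B_R$-geodesic with both endpoints outside $B_{R/2}$. A point $z\in B_{R/2}$ is a \emph{branch point} if two $R$-geodesics pass through $z$ and do not coincide in any neighbourhood of $z$. By Lemma \ref{lem:internal}(1), two $R$-geodesics which share two points of $B_{R/2}$ also share the segment between them. A given pair therefore produces at most two branch points. Let $\Br(\rho,R)$ be the event that $\overline{B_\rho}$ contains a branch point.

\begin{lemma}\label{lem:count}
For each $a\in(0,1)$ there is an $M$ such that, for large $R$, there are at most $M$ branch points in $B_{R^a}$ outside an event in $\cF_1$ of probability at most $R^{-6}$. Moreover, $\PP(\Br(1,R))\leq R^{-2+o(1)}$.
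\end{lemma}
\begin{proof}
By Lemma \ref{lem:internal}(4), with probability tending to one as $M_0\to\infty$, some set of $M_0$ points of $\A_{2r,4r}$ meets every chord joining the two circles of this annulus. By Lemma \ref{lem:indep}, if $M_0$ is large, then this holds for some $r\in[R^a,R/16]$ with probability at least $1-R^{-6}$. An $R$-geodesic through $z\in B_{R^a}$ then contains a segment through $z$ with both endpoints in that set. Such a segment is determined by its endpoints, so we may take $M=2M_0^4$.

For $|x|\leq R^a/2$, a branch point in $\overline{B_1(x)}$ defined relative to the disc $B_{2R}(x)$ is also a branch point relative to $B_R$. Averaging over $x$ gives $\PP(\Br(1,2R))\leq R^{-6}+CMR^{-2a}$, and we let $a\uparrow1$.
\end{proof}

\begin{lemma}\label{lem:meas}
If $R\geq10\rho$, then $\Br(\rho,R)\in\cG_{2\rho}$.
\end{lemma}
\begin{proof}
Consider two realisations $h,h'$ which satisfy our almost sure statements and have the same $Y_{2\rho}$. It suffices to show that if the event occurs for $h$, then it occurs for $h'$. Given an $R$-geodesic $P$ for $h$ and a small $\delta>0$, replace each of its excursions in $B_{\rho+\delta}$ which reaches $\overline{B_\rho}$ by a path in $\overline{B_{2\rho}}$ having the same length for $h'$. The result is an $R$-geodesic for $h'$, which by Lemma \ref{lem:internal}(1) does not depend on $\delta$. By symmetry, it agrees with $P$ whenever either is outside $\overline{B_\rho}$.

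Now consider two excursions of $R$-geodesics in $B_{3\rho}$, with endpoints $u,v$ and $u',v'$. We claim that if they meet for $h$, then they meet for $h'$. This is clear if the pairs of endpoints overlap or interlace. Otherwise, suppose that the cyclic order is $u,v,v',u'$, and let $d$ be the internal metric of $\overline{B_{3\rho}}$. A path from $u$ to $v'$ meets every path from $v$ to $u'$, so
\[
d(u,v')+d(v,u')\geq d(u,v)+d(u',v').
\]
If the excursions meet, equality holds. Conversely, in the case of equality, a common point of minimisers for the left side lies on both excursions, by their uniqueness. The four distances are the same for $h$ and $h'$, and the claim follows.

The intersection of the excursions is a segment, possibly a single point. If both of its ends lie outside $\overline{B_\rho}$ for $h'$, then these are also its ends for $h$. This proves the lemma.
\end{proof}

We shall need the bound of Lemma \ref{lem:count} uniformly over alterations of the field. Set
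\[
v(R)=\sup_{\|K\|_1\leq1}\EE[|K|;\Br(1,R)],\qquad\beta=\min\Big\{2,\ \liminf_{R\to\infty}\frac{-\log v(R)}{\log R}\Big\}.
\]
We shall prove that $\beta=2$ together with Proposition \ref{prop:qc}.

\subsection{The cost of a fourth arm}
Fix $0<a<a'\leq1/2$ and write $\rho=R^a$, $\rho'=R^{a'}$. Suppose that $\overline{\A_{\rho,\rho'}}$ contains no branch point. The crossings of this annulus by $R$-geodesics are then called \emph{arms}. Distinct arms are disjoint, an $R$-geodesic which meets an arm contains it, and there are finitely many arms by Lemma \ref{lem:internal}(4). Two arms are \emph{linked} if some $R$-geodesic runs inwards along one of them and makes its next crossing along the other.

We split the event that $\overline{\A_{\rho,\rho'}}$ contains no branch point into two parts. On $\Four(a,a')$, there are at least four arms and some arm is linked to two others. The remaining part is called $\Sm(a,a')$.

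Let $H,m$ be large and put $W=\A_{2,H/2}$. We say that the scale $1$ is \emph{thin} if there do not exist four disjoint chords of $W$ joining its two circles. We say that it is \emph{good} if the following hold.
\begin{enumerate}
\item[(i)] $\around(\A_{4,5})<\across(\A_{H/5,H/4})$.
\item[(ii)] Let $\Gamma$ be any union of chords of $W$, pairwise disjoint inside $W$, which includes a chord joining the two circles and contains at most three crossings of $\A_{4,H/4}$. Then there is an $l\leq m$ such that $g_l\geq0$ is supported in $\A_{3,H/3}\setminus\Gamma$, $|(h,g_l)_\nabla|\leq m$, and the scale $1$ is thin for $h+g_l$.
\end{enumerate}
The scale $r$ is thin or good if the scale $1$ is so for $h(r\,\cdot)$. Both properties are determined by the field in $\A_{r,Hr}$.

\begin{lemma}\label{lem:good}
We can choose $H,m$, $H'>H$ and $c>0$ so that, for all $r$ and $n$, the probability that fewer than $cn$ of the scales $r(H')^j$, $0\leq j<n$, are good is at most $(H')^{-(2+c)n}$.
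\end{lemma}
\begin{proof}
We first show that for fixed $H$, the probability of (ii) tends to one as $m\to\infty$. By Lemma \ref{lem:internal}(4), there are finitely many possibilities for $\Gamma\cap\overline{\A_{3,H/3}}$, so it suffices to find a suitable bump function for each $\Gamma$. Write $Z=\overline{\A_{4,H/4}}$, and let $\pi_1,\dots,\pi_k$ be the components of $\Gamma\cap\A_{3,H/3}$ which meet $Z$. Choose disjoint closed neighbourhoods $N_i\subset\A_{3,H/3}$ of the sets $\pi_i\cap Z$ with $N_i\cap\Gamma\subset\pi_i$. We use Lemma \ref{lem:walls} with $O=\A_{3,H/3}\setminus(\Gamma\cup\bigcup_iN_i)$.

Suppose that for every $n$, some chord $P_n$ for $h+g^{(n)}$ contains a point $z_n\in Z\setminus\Gamma$. Along a subsequence, $P_n\to P$ and $z_n\to z\in N_i$ for some $i$. The simple path $P$ can enter and leave $\pi_i\cup N_i$ only through the two ends of $\pi_i$. By minimality and Lemma \ref{lem:internal}(1), it follows $\pi_i$ between them. Hence $z\in\pi_i\cap Z$, so that $z\notin\overline O$, and $P_n$ eventually coincides with $\pi_i$ near $z$. This is a contradiction. Thus for some $n$, all chords for $h+g^{(n)}$ meet $Z$ only within $\Gamma$, and the scale is then thin.

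Next, the ratio $\across(\A_{H/5,H/4})/\around(\A_{4,5})$ equals $H^{\xi Q}e^{\xi(h_H(0)-h_1(0))}$ times a variable whose moments of each order are bounded uniformly in $H$. The Gaussian $h_H(0)-h_1(0)$ has variance $\log H$. Fix $q\in(2,Q^2/2)$, which is possible as $Q>2$. For $H$ large and then $m$ large, a scale fails to be good with probability at most $H^{-q}$. With $H'=\Lambda H$, Lemma \ref{lem:indep} bounds the probability in the statement by $2^nH^{-q(1-c)n(\Lambda-1)/(\Lambda+1)}$. We choose $\Lambda$ large and $c$ small, and then $H$ large.
\end{proof}

\begin{lemma}\label{lem:four}
There is a $c>0$, not depending on $a,a'$, such that uniformly over $\|K\|_1\leq1$,
\[
\EE[|K|;\Four(a,a')]\leq R^{-\beta+2a-c(a'-a)+o(1)}.
\]
\end{lemma}
\begin{proof}
Consider the scales $\rho(H')^j$ for $0\leq j<n=\lfloor\log(\rho'/\rho)/\log H'\rfloor$. On $\Four=\Four(a,a')$, none of them is thin. Moreover, there are two $R$-geodesics $P,P'$ which enter along the same arm and leave along different ones. They have a branch point, which must lie in $B_\rho$.

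At a good scale, (i) prevents a geodesic from crossing the corresponding copy of $\A_{4,H/4}$ outwards and then inwards. Thus each of $P,P'$ crosses it at most twice, and one crossing is shared. So (ii) applies to the chords contained in $P\cup P'$. Suppose that all the scales in a set $J$ are good, and add to $h$ the rescaled bump functions given by (ii) at these scales. They are non-negative and vanish on $P\cup P'$, so $P$ and $P'$ remain $R$-geodesics. The value of $K$ is unchanged, and the set of thin scales becomes exactly $J$. There are at most $m^{|J|}$ possibilities for the added function. By \eqref{eq:CM}, there is a constant $\vartheta>0$ such that
\[
\EE[|K|;\Br(\rho,R),\ J\text{ is the set of thin scales}]\geq\vartheta^{|J|}\,\EE[|K|;\Four,\ \text{all scales in $J$ are good}].
\]
Let $E$ be the event that there are fewer than $cn$ good scales. Summing over $J$, we obtain
\[
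(1+\vartheta)^{cn}\,\EE[|K|;\Four\setminus E]\leq\EE[|K|;\Br(\rho,R)]\leq v(R/\rho).
\]
On the other hand, Lemma \ref{lem:good} and both parts of \eqref{eq:interp}, with $\theta$ small, give $\|K\one_E\|_{\Lambda\rho'}\leq C(\rho/\rho')^{2+c/2}$. Therefore
\[
\EE[|K|;\Four\cap E]\leq\EE[|K|\one_E;\Br(\Lambda\rho',R)]\leq C(\rho/\rho')^{2+c/2}\,v(R/(\Lambda\rho')).
\]
The lemma follows, since $v(r)\leq r^{-\beta+o(1)}$ and $\beta\leq2$.
\end{proof}

\subsection{Smoothing along the arms}
Let $\PP_{\mathrm{in}}$ denote the law of $h|_{B_1}$.

\begin{lemma}\label{lem:smooth}
For each large $R$, there are an event $E$ determined by the field in $\A_{1,R}$, with $\PP(E^c)\leq R^{-6}$, and a finite measure $\nu$ such that the law of $(h|_{B_1},Y_R)$ restricted to $\Sm(a,a')\cap E$ is bounded by $\PP_{\mathrm{in}}\otimes\nu$.
\end{lemma}
\begin{proof}
Normalise by $h_R(0)=0$. Call a point \emph{marked} if it divides the length of some $\Gamma_{u,v}$ in a rational ratio, where $u,v$ are rational and $D_h(u,v)<D_h(u,\partial U)$ for a rational disc $U\ni u$. Such a point is specified by discrete data and the field in its disc $U$. By Lemma \ref{lem:internal}(3), marked points with arbitrarily small discs are dense in each arm.

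On the $i$th arm, choose nearby marked points $p_i,q_i$, met in this order when the arm is traversed inwards. Choose disjoint rational discs $U_i\subset\A_{\rho,\rho'}$ containing the segments $[p_i,q_i]$. Choose a rational disc $O_i$, with closure in $U_i$, which meets $[p_i,q_i]$. By Lemma \ref{lem:internal}(4), we can arrange that $\overline{O_i}$ meets no other part of any $R$-geodesic, nor the disc of any of the chosen marked points. Let $\psi_i\geq0$ be a bump function supported in $O_i$ whose integral along $[p_i,q_i]$ is positive. The discrete data in these choices, together with the graph $\mathsf G$ of links, form a \emph{label}, which ranges over a countable set.

The trace of the $R$-geodesics on $\overline{\A_{\rho,\rho'}}$ is a union of traces of chords of $\A_{\rho/2,2\rho'}$. Thus the field in $\A_{2,R}$ determines a finite list of labels, one of which can be used whenever $\Sm(a,a')$ occurs. For a large $m$, let $E$ be the event on which the following hold.
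\begin{itemize}
\item All labels in the list are among the first $m$, and the corresponding integrals of the $\psi_i$ are at least $1/m$.
\item The diameter of $\overline{\A_{\rho,\rho'}}$ in the internal metric of $\A_{2,R}$ is at most $m$.
\item The density of the law of $(h|_{B_1},h|_{\CC\setminus\overline{B_2}})$ with respect to the product of its marginals is at most $m$.
\end{itemize}
This density is the Mehler kernel evaluated at $(\alpha_k(1),\alpha_k(2))_{k\geq1}$. So $E$ is determined by the field in $\A_{1,R}$, and $\PP(E^c)\leq R^{-6}$ for large $m$. It remains to prove the bound on the part of $\Sm(a,a')\cap E$ where one fixed label is used.

Let $\ell_i=D_h(p_i,q_i;U_i)$ and $c_{ij}=D_h(q_i,q_j;B_R\setminus\bigcup_l\overline{O_l})$. For linked arms $i,j$, we have
\[
d_{ij}:=D_h(p_i,p_j;B_R)=\ell_i+\ell_j+c_{ij}\leq m.
\]
Let $\omega$ be the field outside $\overline{B_2}\cup\bigcup_l\overline{O_l}$. We claim that on our event, $Y_R$ is a fixed function of $\omega$ and $d=(d_{ij})_{ij\in\mathsf G}$. Indeed, take a minimising sequence of paths in $B_R$ between two points of $\A_{R/2,R}$. These make boundedly many excursions in $B_{R/2}$ which reach $\overline{B_{R/4}}$, and along a subsequence the excursions converge to $R$-geodesics. An $R$-geodesic meets $\overline{B_2}\cup\bigcup_l\overline{O_l}$ only during segments from $p_i$ to $p_j$ with $ij\in\mathsf G$. So the distance can be computed by deleting this set from $B_R$ and adding a shortcut of length $d_{ij}$ from $p_i$ to $p_j$ for each $ij\in\mathsf G$. This proves the claim.

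Write $h=h^\perp+\sum_it_i\psi_i$, where the $t_i$ are independent Gaussians, independent of $h^\perp$. The field $h^\perp$ determines $h|_{B_1}$, $\omega$, the marked points, the $c_{ij}$ and the above density. Given $h^\perp$, the length $\ell_i$ is a non-decreasing, locally Lipschitz function of $t_i$ alone. On our event its lower left derivative is at least $\xi/m$, as is seen by using $[p_i,q_i]$ as a competitor. So, given $h^\perp$, the law of $(\ell_i)$ restricted to our event has a bounded density and bounded support.

On $\Sm(a,a')$, the graph $\mathsf G$ is a matching or a subgraph of a triangle. In both cases the linear map $(\ell_i)\mapsto(\ell_i+\ell_j)_{ij\in\mathsf G}$ is onto, so $d$ too has a bounded conditional density. Thus the law of $(h|_{B_1},\omega,d)$ on our event is at most a constant times the product of $\PP_{\mathrm{in}}$, the law of $\omega$, and Lebesgue measure on $[0,m]^{\mathsf G}$. The lemma follows from the claim.
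\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:qc}]
Let $M$ be given by Lemma \ref{lem:count} for $a=1/2$. Put $a_k=\delta^k/2$, where $\delta>0$ satisfies $2\delta<c(1-\delta)$ for the constant $c$ of Lemma \ref{lem:four}. If $B_{R^{1/2}}$ contains at most $M$ branch points, then one of the closed annuli with radii $R^{a_{k+1}},R^{a_k}$, for $1\leq k\leq2M+1$, contains none. Let $G$ be the union over these $k$ of the events $\Sm(a_{k+1},a_k)\cap E$ from Lemma \ref{lem:smooth}. It is determined by $h|_{B_R}$. By Lemmas \ref{lem:count} and \ref{lem:four} and the Cauchy--Schwarz inequality, there is a $c_1>0$ such that for large $R$,
\[
\EE[|K|;G^c]\leq R^{-\beta-2c_1}\|K\|_1.
\]
By Lemma \ref{lem:smooth}, after discarding the part of $\nu$ which is singular to the law of $Y_R$, we can write
\begin{equation}\label{eq:kernel}
\EE[K\one_G\mid\cG_R]=\int k(x,Y_R)K(x)\,\PP_{\mathrm{in}}(dx),\qquad0\leq k(x,Y_R)\leq w(Y_R),\quad\EE w(Y_R)<\infty.
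\end{equation}
Take $\theta$ small in \eqref{eq:interp}, and then $R$ large with $R'=\Lambda R=2^p$ for an integer $p$. Splitting $K=K\one_G+K\one_{G^c}$ gives a decomposition $T^p=T_1+T_2$ into positive contractions, with $\|T_2\|\leq(R')^{-\beta-c_1}$.

We first show that $\beta=2$. Let $K\geq0$ satisfy $\|K\|_1\leq1$. By \eqref{eq:kernel} and \eqref{eq:interp}, there is an $m$ not depending on $K$ such that $(\EE[K\one_G\mid\cG_R]-m)_+$ has $\|\cdot\|_{R'}$-norm at most $(R')^{-\beta-c_1}$. Hence $\EE[K\mid\cG_{R'}]\leq m+K'$ with $\|K'\|_{R'}\leq2(R')^{-\beta-c_1}$. For $r\geq10$ we have $\Br(1,R'r)\subset\Br(R',R'r)\in\cG_{R'}$ by Lemma \ref{lem:meas}, and so
\[
v(R'r)\leq m\,\PP(\Br(1,r))+2(R')^{-\beta-c_1}v(r).
\]
We iterate this with $R'$ fixed and use Lemma \ref{lem:count}. The result is $\beta\geq\min\{2,\beta+c_1/2\}$, that is, $\beta=2$.

Next, $T_1T_2^jT_1$ is compact for each $j\geq0$. Indeed, by \eqref{eq:kernel} and positivity, the image of a bounded sequence under $T_2^jT_1$ is dominated by one integrable function. It therefore has a subsequence which converges weakly in $L^1$. By dominated convergence, the operator \eqref{eq:kernel} maps this subsequence to one that converges in $L^1$, and hence in $\|\cdot\|_{R'}$ by \eqref{eq:interp}. It follows that $(T_1+T_2)^n$ is within $(n+1)\|T_2\|^{n-1}$ of a compact operator. The essential spectral radius of $T^p$ is thus at most $\|T_2\|<4^{-p}$.
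\end{proof}

\section{The leading spectrum}\label{sec:leading}

Fix a smooth radial probability density $\eta$ supported in $B_{1/10}$, and write $\varphi=\eta*h$. With $\Box=[-1/2,1/2]^2$, define the centred functionals
\[
\sV=\int_\Box|\nabla\varphi|^2-2\pi\int\eta^2,\qquad\sJ=\int_\Box\Delta\varphi,
\]
which belong to $\cB_1$. The following proposition is all that we shall need from Sections \ref{sec:transfer} and \ref{sec:leading}.

\begin{proposition}\label{prop:expansion}
There is a $c>0$ with the following property. Let $r\geq1$ be a power of two. On the space of $K\in\cB_r$ invariant under rotation by $\pi/2$, there are bounded linear forms $b,\sigma,\lambda$ such that $K^\perp=K-b(K)-\sigma(K)\sV-\lambda(K)\sJ$ satisfies
\[
\big\|\EE[K^\perp\mid\cG_R]\big\|_R\leq C_rR^{-2-c}\|K\|_r\qquad\text{for all }R\geq r.
\]
\end{proposition}

\subsection{A zero-one law for additive statistics}

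\begin{proposition}\label{prop:01}
Suppose that for all distinct rational $u,v$, we are given a random function $f_{u,v}\in L^\infty(\mu_{u,v})$, bounded by a deterministic constant, such that the following hold.
\begin{enumerate}
\item[(a)] We have $f_{u,v}=f_{u',v'}$ almost everywhere on $\Gamma_{u,v}\cap\Gamma_{u',v'}$.
\item[(b)] For each rational disc $U\ni u$, on the event $D_h(u,v)<D_h(u,\partial U)$, the function $f_{u,v}$ is determined by $h|_U$.
\item[(c)] The family commutes with rational translations, and it commutes with dilation by $2$ up to a deterministic factor of modulus one.
\end{enumerate}
Then, almost surely, all the $f_{u,v}$ are equal almost everywhere to one deterministic constant.
\end{proposition}
\begin{proof}
By (a) and Lemma \ref{lem:internal}(3), the family defines a function $f$ almost everywhere on each $U$-geodesic, for every open $U$. By (b), it is locally determined by the field. For a subset $\pi$ of a geodesic with length measure $\mu$, set $\osc(\pi)=\inf_{z\in\CC}\int_\pi|f-z|\,d\mu$.

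It suffices to show that $f$ is constant on each $\Gamma_{u,v}$. Indeed, by confluence at rational points, the constant is then the same for all $u,v$. It is determined by the field in every neighbourhood of $0$, and so it is deterministic.

Suppose instead that $f$ is non-constant on some $\Gamma_{u,v}$ with positive probability. Consider the event that $B_{2^k}(y)$ contains a geodesic segment of positive oscillation. It is determined by the field in this disc, and by (c) its probability does not depend on $k\in\ZZ$ or on the rational point $y$. This probability is positive, and by tail triviality as $k\to-\infty$, it equals one. Thus every open set contains such a segment.

\emph{Step 1: planting a segment.} Let $\Gamma$ be a union of chords of $B_3$, pairwise disjoint inside $B_3$, which meets $B_1$. We claim that there are a bump function $g$ supported in $B_2$ and a segment $\pi\subset B_2$ such that:
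\begin{itemize}
\item for some arc of $\Gamma$ in $B_1$, the $D_{h+g}$-distance between its ends is less than its $D_h$-length, and $g$ vanishes on the rest of $\Gamma$;
\item every chord for $h+g$ which meets $\{g<0\}$ contains $\pi$, and $\osc(\pi)>0$ for $h+g$.
\end{itemize}
Take an arc of $\Gamma$ in $B_1$. Near its middle but off $\Gamma$, choose an interior segment $\pi^+$ of a geodesic, containing in its own interior a segment $\pi$ of positive oscillation. Any two points of a connected open set are joined in it by a path of finite length, and a slit does not disconnect a domain. So we can replace our arc by a simple arc $\pi^*\subset B_2$ of finite length, which has the same ends, contains $\pi^+$, and avoids the rest of $\Gamma$. Let $\Gamma^*$ be the resulting set.

Choose a bump function $g^0\leq0$, constant near $\pi^+$, whose support lies in $B_2$ and meets $\Gamma^*$ only in the interior of $\pi^*$. We take it so negative that $\pi^*$ is shorter for $h+g^0$ than the original arc was for $h$. Let $N$ be a small closed neighbourhood of $\pi$, and apply Lemma \ref{lem:walls} to $h+g^0$ with $O=B_2\setminus(\Gamma^*\cup N)$. A limit of chords meeting the support of $g^0$ must pass through both ends of $\pi^+$ and stay in $\pi^+\cup N$ between them. By minimality it follows $\pi^+$, and so the chords eventually contain $\pi$. Hence $g=g^0+g^{(n)}$ has the required properties for large $n$. Here we use that $g$ is constant on $N$, so that $f$ is unchanged on $\pi$.

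\emph{Step 2: counting by length.} For dyadic $\ep$, call $y\in\ep\ZZ^2$ \emph{fertile} if the following holds for the field $h(y+\ep\,\cdot)$. For every $\Gamma$ as in Step 1, one can take $g=g_l$ with $l\leq m$ and $|(h,g)_\nabla|\leq m$, and with the oscillation of $\pi$ for $h+g$ at least $m^{-1}\around(\A_{50,51})$. By Step 1 and Lemma \ref{lem:internal}(4), the probability of this tends to one as $m\to\infty$. By (c), it does not depend on $\ep$ or $y$.

Normalise by $h_1(0)=0$ and write $P=\Gamma_{0,1}$, $\mu=\mu_{0,1}$. For small $\ep$, let $S_\ep$ be the set of fertile $y\in\A_{1/4,3/4}$ such that $P$ meets $B_\ep(y)$. For $y\in S_\ep$, adding the corresponding bump function decreases $D_h(0,1)$. The new geodesic must therefore meet $\{g<0\}$, and so it contains $\pi$. Also $\mu(B_{50\ep}(y))\leq\around(\A_{50\ep,51\ep}(y))$, as $P$ is a geodesic. By \eqref{eq:CM},
\begin{equation}\label{eq:osc}
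\EE\sum_{y\in S_\ep}\mu(B_{50\ep}(y))\leq C_m\,\EE\sum_{y\in\ep\ZZ^2}\osc(P\cap B_{2\ep}(y)).
\end{equation}
The sum on the right is at most $CD_h(0,1)$. It tends to zero as $\ep\to0$, as one sees by approximating $f$ in $L^1(\mu)$ by continuous functions. So both sides of \eqref{eq:osc} tend to zero.

The event that all $y\in\ep\ZZ^2\cap\A_{20\ep,30\ep}(x)$ are fertile is determined by the field in $\A_{14\ep,81\ep}(x)$. Fix $m$ large. By Lemma \ref{lem:indep} and a union bound, with probability tending to one as $n\to\infty$, each $x\in16^{-2n}\ZZ^2\cap B_1$ satisfies this event for at least half of the values $\ep=16^{-j}$, $n<j\leq2n$. Let $z\in P\cap\A_{1/3,2/3}$ and let $x$ be the nearest grid point. The geodesic meets $\partial B_{25\ep}(x)$, so for each of these values of $\ep$ we have $z\in B_{50\ep}(y)$ for some $y\in S_\ep$. The average over $j$ of the left side of \eqref{eq:osc} is thus at least $\frac12\EE\mu(\A_{1/3,2/3})-o(1)$, a contradiction.
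\end{proof}

\subsection{Identification of the spectrum}
By Proposition \ref{prop:qc}, the spectral projection $\Pi$ of $T$ associated with $\{|z|\geq1/4\}$ has a finite-dimensional range $\cE$, and $T$ has spectral radius less than $1/4$ on $\ker\Pi$. Since $T(K_{1/2})=T^2K$, we have $\Pi(K_{1/2})=T\Pi K$. We may therefore extend $\Pi$ consistently to $\cB_{2^k}$ by $\Pi K=(T|_\cE)^{-k}\Pi(K_{2^{-k}})$.

\begin{lemma}\label{lem:onedim}
If $r\geq1$ is a power of two, $K\in\cB_r$ and $\EE[K\mid\cF_r]=0$, then $\Pi K$ is a multiple of $\Pi\sJ$.
\end{lemma}
\begin{proof}
By scaling, the space of these $\Pi K$ has the same dimension for all $r$, and it contains $\Pi\sJ$. So it suffices to treat $r=1$. By truncating and recentring, we can approximate $K$ in $\cB_4$ by bounded functionals which have conditional mean zero given $\cF_1$, and which vanish unless $\around(\A_{2,3})\leq m\across(\A_{3,4})$ for some constant $m$. As $\Pi$ is continuous, we may assume that $K\in\cB_4$ is of this kind.

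\emph{Step 1: test variables.} Normalise by $h_1(0)=0$, and consider variables
\[
F=F_0\,\Psi\big(D_{h+g}(u_1,v_1),\dots,D_{h+g}(u_l,v_l)\big).
\]
Here $F_0$ is bounded and $\cF_{1/2}$-measurable, $\Psi\in C_c^\infty(\RR^l)$, the $u_i,v_i$ are rational points of $\A_{1/2,1}$, and $g$ is a bump function supported in this annulus. For $w\in C_c^\infty(B_{1/4})$ and $K'\in\cB_4$, put
\[
I_k(K')=4^k\int w(x)\,\EE[K'_{2^{-k},x}F]\,dx.
\]
For $|x|<1/4$, the variable $F$ is measurable for the translate of $\cG_{1/4}$ by $x$. Hence, as $k\to\infty$,
\begin{equation}\label{eq:Ik}
I_k(K')=I_2\big((4T)^{k-2}\Pi K'\big)+o(1).
\end{equation}
As $F$ and $w$ vary, the forms $I_2$ separate the points of $\cE$. Indeed, if they all vanish at $K'\in\cE$, then $\EE[K'_{1/4}F]=0$ for all $F$, by continuity of translations in $L^1$. Taking $g$ very large in thinner and thinner annuli next to $\partial B_1$ recovers the internal distances in $B_1$. So $T^2K'=0$, and thus $K'=0$. By \eqref{eq:Ik}, it now suffices to find a constant $\lambda$ such that $I_k(K-\lambda\sJ)\to0$ for all $F$ and $w$.

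By the Cameron--Martin formula, we may take $g=0$ at the price of allowing $F_0\in L^2$. Write $d=(D_h(u_i,v_i))_i$. By Weyl scaling and uniqueness of geodesics, the derivative of $D_h(u,v)$ in the direction $w$ is $\xi\mu_{u,v}(w)$. Gaussian integration by parts gives
\begin{equation}\label{eq:IJ}
I_k(\sJ)\to-2\pi\,\EE[(h,w)_\nabla F]=-2\pi\xi\,\Sigma,\qquad\Sigma=\sum_i\EE[F_0\,\partial_i\Psi(d)\,\mu_{u_i,v_i}(w)].
\end{equation}

\emph{Step 2: reduction to a measure on geodesics.} Let $\ep=2^{-k}$. If $u,v\notin B_{4\ep}(x)$, let $\delta^{\ep,x}_{u,v}\geq0$ be the increase of $D_h(u,v)$ when paths are forbidden to enter $B_{2\ep}(x)$. Otherwise set it to zero. Rerouting along a loop shows that $\delta_{u,v}^{\ep,x}\leq m\,\mu_{u,v}(B_{4\ep}(x))$ whenever $K_{\ep,x}\neq0$. So the measure $\nu^k_{u,v}(dx)=\ep^{-2}K_{\ep,x}\delta^{\ep,x}_{u,v}\,dx$ satisfies, for all continuous $w$,
\begin{equation}\label{eq:dom}
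\int|w|\,d|\nu^k_{u,v}|\leq C\int\sup_{B_{4\ep}(z)}|w|\ \mu_{u,v}(dz).
\end{equation}
The increased distances are determined by the field outside $\overline{B_\ep(x)}$, given which $K_{\ep,x}$ has mean zero. We subtract from $F$ its value at the increased distances, and expand $\Psi$ to first order. Since $\sup_x\mu_{u,v}(B_{4\ep}(x))\to0$, dominated convergence yields
\begin{equation}\label{eq:IK}
I_k(K)=-\sum_i\EE[F_0\,\partial_i\Psi(d)\,\nu^k_{u_i,v_i}(w)]+o(1).
\end{equation}
In particular, $I_k(K)$ is bounded. By \eqref{eq:Ik} it is, up to $o(1)$, an exponential polynomial in $k$ whose bases have modulus at least one. It is therefore a finite sum $\sum_{|\zeta|=1}A_\zeta\zeta^k+o(1)$, where $A_\zeta$ is the Ces\`aro limit of $\zeta^{-k}I_k(K)$.

\emph{Step 3: applying the zero-one law.} Fix a free ultrafilter on the positive integers, and let $|\zeta|=1$. By \eqref{eq:dom}, the variables $D_h(u,v)^{-1}n^{-1}\sum_{k=1}^n\zeta^{-k}\nu^k_{u,v}(w)$ are uniformly bounded, so they have a weak limit in $L^2(\PP)$ along the ultrafilter. Again by \eqref{eq:dom}, this limit equals $D_h(u,v)^{-1}\int wf_{u,v}\,d\mu_{u,v}$ for a bounded random function $f_{u,v}$ not depending on $w$. We check the hypotheses of Proposition \ref{prop:01}.

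Dilation by $2$ shifts $k$ by one, so (c) holds with the factor $\zeta^{\pm1}$. Next, as $\ep\to0$, shortest paths from $u$ to $v$ avoiding $B_{2\ep}(x)$ converge to $\Gamma_{u,v}$, uniformly over the $x$ with $K_{\ep,x}\neq0$. On the event in (b), they eventually stay in $U$, and this proves (b). For (a), let $[p,q]$ be a segment interior to both $\Gamma_{u,v}$ and $\Gamma_{u',v'}$, and let $x$ range over a small neighbourhood of an interior point of $[p,q]$. By Lemma \ref{lem:internal}(2), for small $\ep$ the above shortest paths pass through $p$ and $q$. Then $\delta^{\ep,x}_{u,v}=\delta^{\ep,x}_{p,q}=\delta^{\ep,x}_{u',v'}$, and (a) follows.

Thus $f$ is a deterministic constant $c_\zeta$, and (c) forces $c_\zeta=0$ when $\zeta\neq1$. By \eqref{eq:IK}, $A_\zeta=-c_\zeta\Sigma$, so $I_k(K)\to-c_1\Sigma$. In view of \eqref{eq:IJ}, we can take $\lambda=c_1/(2\pi\xi)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:expansion}]
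Expand $\EE[K\mid\cF_r]$ in Hermite polynomials of the $\alpha_k(r),\overline{\alpha_k(r)}$, giving these variables the weight $k$. Conditioning on $\cF_R$ multiplies the coefficient of a polynomial of weight $n$ by $(r/R)^n$. Rotation by $\pi/2$ multiplies $\alpha_k$ by $i^k$, so the invariant polynomials of weight at most two are spanned by $1$ and $|\alpha_1|^2-\EE|\alpha_1|^2$. The latter appears in $\EE[\sV\mid\cF_r]$ with a non-zero coefficient. So there are bounded linear forms $b,\sigma$ such that $K^*=K-b-\sigma\sV$ satisfies $\|\EE[K^*\mid\cF_R]\|_R=O(R^{-3})$.

We have $\|(T|_\cE)^{-k}\|\leq4^{k+o(k)}$, and so $\Pi\,\EE[K^*\mid\cF_R]\to0$ along powers of two. Applying Lemma \ref{lem:onedim} to $K^*-\EE[K^*\mid\cF_R]$, we find that $\Pi K^*=\lambda(K)\Pi\sJ$ for a bounded linear form $\lambda$. Hence $\Pi K^\perp=0$. The estimate follows from the bound on the spectral radius in $\ker\Pi$ when $R$ is a power of two, and by monotonicity for other $R$.
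\end{proof}

\section{Proof of the main result}\label{sec:proof}

We now also let $h$ denote the GFF on the torus $\TT_N=\RR^2/N\ZZ^2$, with law $\PP_N$ and covariance $2\pi(-\Delta)^{-1}$. It has the same Markov property as in the plane, so its metric is defined by locality and local absolute continuity. Let $\sys(h)$ be the infimal length of a non-contractible loop, and set
\[
\Theta=\xi^{-1}\log\sys(h)-N^{-2}\int_{\TT_N}h.
\]
This does not depend on the additive constant. For small real $s$, let $\PP_{N,s}$ be the probability measure proportional to $\exp(s\int_{\TT_N}|\nabla\varphi|^2)\,\PP_N$. Theorem \ref{thm:main} is a consequence of the next two propositions.

\begin{proposition}\label{prop:exponent}
For small real $s$, we have $\Theta/\log N\to a_sQ(a_s\xi)$ in $\PP_{N,s}$-probability as $N\to\infty$, where $a_s=(1-4\pi s)^{-1/2}$.
\end{proposition}

\begin{proposition}\label{prop:char}
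There are integers $L,N_0\geq2$, constants $s_0,t_0,C>0$, and holomorphic functions $\theta_n$ on $\{|s|<s_0\}$ with $|\theta_n|\leq Cn$, such that for $N=N_0L^n$ and real $s,t$ with $|s|<s_0$, $|t|\leq t_0$,
\[
\big|e^{-it\theta_n(s)}\,\EE_{N,s}[e^{it\Theta}]-1\big|\leq1/10.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:exponent} and \ref{prop:char}]
Let $s$ be small and real. Characteristic functions are bounded by one, so $e^{t_0|\operatorname{Im}\theta_n(s)|}\leq10/9$. Hence $\EE_{N,s}\cos(t(\Theta-\operatorname{Re}\theta_n(s)))\geq1/2$ for $|t|\leq t_0$. Averaging over $t$ shows that $|\Theta-\operatorname{Re}\theta_n(s)|\leq4/t_0$ with probability at least $1/4$. By Proposition \ref{prop:exponent},
\[
\theta_n(s)/(n\log L)\to a_sQ(a_s\xi).
\]
The functions on the left are holomorphic and uniformly bounded, so by Vitali's theorem the limit is analytic near $s=0$. Thus $Q$ is analytic near $\xi$, which was an arbitrary point of $(0,\xi_c)$.

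It follows that $\gamma=Q-\sqrt{Q^2-4}$ is analytic in $\xi$. The ratio $\gamma/\xi=d_\gamma$ is increasing, so $d\gamma/d\xi\geq\gamma/\xi>0$. The inverse function $\xi(\gamma)$ is therefore analytic, and so is $d_\gamma=\gamma/\xi(\gamma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exponent}]
Take $h\sim\PP_N$ with mean zero. Applying to $h$ the Fourier multiplier $(1-4\pi s\hat\eta^2)^{-1/2}$ gives a field $h^s$ with law $\PP_{N,s}$. We have $h^s=h+(a_s-1)\varphi+\psi$, where the multiplier of $\psi$ is a Schwartz function vanishing to second order at $0$. For $x\in\ZZ^2$, let $\fh^x$ be the harmonic part of $h$ in $B_3(x)$. The suprema over $B_2(x)$ of $|\psi|$, $|\varphi-\varphi(x)|$ and $|\fh^x-\varphi(x)|$ have Gaussian tails, uniformly in $N$. By Weyl scaling, the moment bounds and a union bound, with probability tending to one, the distances across and around $\A_{1,1.1}(x)$ for $D_{h^s}$ are both
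\[
N^{o(1)}e^{a_s\xi\varphi(x)},\qquad\text{simultaneously for all }x.
\]
The same holds for the $\gamma'$-LQG metric of $h$, where $\gamma'$ corresponds to $\xi'=a_s\xi$.

Take a non-contractible loop, and consider the points $x$ whose unit squares it meets. It crosses each of the corresponding annuli, which have bounded overlap. Conversely, a union of loops around these annuli contains a non-contractible loop. So the values of $\sys$ for the two metrics agree up to a factor $N^{o(1)}$. By scaling, the value for the second metric has the law of $N^{\xi'Q(\xi')}$ times a fixed positive random variable.
\end{proof}

The rest of the section is devoted to Proposition \ref{prop:char}.

\subsection{Polymers and norms}
We work both in the plane and in tori. A \emph{square} is a set $\Box_y=y+\Box$ with $y\in\ZZ^2$, and a \emph{polymer} is a non-empty, connected, finite union of squares. Squares sharing a corner are connected. For a finite union $X$ of squares, let $|X|$ be their number, and let $X^a$ be the open $a$-neighbourhood of $X$ in the supremum norm. Write $\EE_X$ for conditional expectation given the field outside $X^{0.4}$. Let $\fh^X$ be equal to $h$ outside $X^{0.4}$ and to its harmonic part inside. For a small absolute constant $\kappa>0$, define
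\[
m_X=\int(h-\fh^X),\qquad G_X=\exp\Big(\kappa\int_{X^{0.3}}|\nabla\fh^X|^2\Big),\qquad\|F\|_X=\operatorname{ess\,sup}\frac{\EE_X|F|}{G_X},
\]
where $F$ is determined by the field in $X^{0.4}$. If $X$ is a whole torus, we set $m_X=0$, $G_X=1$ and $\EE_X=\EE$. If $X$ is the union of disjoint polymers $X_i$, then $m_X=\sum_im_{X_i}$, and the Markov property gives
\begin{equation}\label{eq:product}
\EE_X\prod_i|F_i|\leq G_X\prod_i\|F_i\|_{X_i}.
\end{equation}

Let $L$ be a large odd integer. A \emph{block} is a set $L\Box_y$. For a union $U$ of blocks, $|U|$ is the number of blocks, and $\EE_U,\fh^U,m_U,G_U,\|\cdot\|_U$ are defined using $U^{0.4L}$ and $U^{0.3L}$. In the rest of the paper, constants written $C$ do not depend on $L$.

\begin{lemma}\label{lem:gauss}
If $\kappa$ is small enough, then the following hold for finite unions $X$ of squares and $U$ of blocks.
\begin{enumerate}
\item $\EE G_X^2\leq C^{|X|}$.
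\item $\EE_UG_X^2\leq C^{|X|}G_U^2$ whenever $X^{0.4}\subset U^{0.2L}$.
\item $\EE_X\exp(\kappa\int_X|\nabla\varphi|^2)\leq C^{|X|}G_X^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be a standard Gaussian on a Hilbert space, and let $q(f)=\|a+Mf\|^2$ with $M$ Hilbert--Schmidt. If $q(f)\leq q_0+\frac18\|f\|^2$ for all $f$, then
\begin{equation}\label{eq:gauss}
\EE e^{2q(Z)}=\det(1-4M^*M)^{-1/2}\exp\sup_f\big(2q(f)-\tfrac12\|f\|^2\big)\leq\exp\big(2q_0+4\|M\|_{\mathrm{HS}}^2\big).
\end{equation}
We apply this to the field being integrated. In each case $\|M\|^2_{\mathrm{HS}}\leq C|X|$, because $\nabla\varphi$ has bounded variance and $\nabla\fh^X=\EE_X\nabla\varphi$ on $X^{0.3}$. Harmonic replacement and convolution with $\eta$ decrease Dirichlet energy. This gives (1) with $q_0=0$, and it gives (3) with $q_0=\log G_X$ on using $|a+b|^2\leq2|a|^2+2|b|^2$.

For (2), we may assume that $U$ is not a whole torus. It suffices to show that for $\phi$ harmonic in $U^{0.4L}$ and $f\in H_0^1(U^{0.4L})$,
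\begin{equation}\label{eq:cutoff}
\int_{U^{0.2L}}|\nabla(\phi+f)|^2\leq\int_{U^{0.3L}}|\nabla\phi|^2+C\int|\nabla f|^2.
\end{equation}
Let $\chi=1-\omega^2$, where $\omega$ is $C/L$-Lipschitz with values in $[0,1]$, vanishes on $U^{0.2L}$, and equals $1$ outside $U^{0.3L}$. Then $|\nabla\chi|^2\leq CL^{-2}(1-\chi)$. Integrating by parts,
\[
2\int\chi\nabla\phi\cdot\nabla f=-2\int f\,\nabla\chi\cdot\nabla\phi\leq\int_{U^{0.3L}}(1-\chi)|\nabla\phi|^2+CL^{-2}\int_{U^c}f^2.
\]
In each block outside $U$, the function $f$ vanishes on a central square of side $0.2L$. By Poincar\'e's inequality, the last term is at most $C\int|\nabla f|^2$. Expanding $\int\chi|\nabla(\phi+f)|^2$ now proves \eqref{eq:cutoff}.
\end{proof}

\begin{lemma}\label{lem:block}
Let $\sB$ be a block, and denote translation by $y$ with a superscript.
\begin{enumerate}
\item We have $\|\sum_{y\in\sB\cap\ZZ^2}\sV^y\|_\sB\leq CL$.
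\item There is an absolute constant $\delta\in(0,1/10)$ such that $\|F^y\|_\sB\leq C\|F\|_{\delta L}$ for all $F\in\cB_{\delta L}$ and $y\in\sB$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on $\phi=\fh^\sB$. On $\sB$ we have $\varphi=\phi+\varphi^0$, where $\varphi^0$ comes from the zero-boundary field. The variable $\int_\sB|\nabla\varphi^0|^2$ has mean $2\pi L^2\int\eta^2+O(1)$. Its variance is $O(L^2)$, since its quadratic form has bounded norm and trace $O(L^2)$. The cross term $\int_\sB\nabla\phi\cdot\nabla\varphi^0$ is centred, with variance at most $C\int_\sB|\nabla\phi|^2\leq CG_\sB$. This proves (1).

For (2), let $u$ be the conditional expectation of $|F^y|$ given the field outside $B_{\delta L}(y)$, and write $\EE^\phi$ for expectation given $\fh^\sB=\phi$. For two values $\phi,\phi'$, apply the Cameron--Martin formula to $\phi-\phi'$, with its value at $y$ subtracted and multiplied by a cutoff. By the Cauchy--Schwarz inequality,
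\[
\EE^\phi|F^y|=\EE^\phi u\leq(\EE^{\phi'}u^2)^{1/2}\exp\Big(C\int_{B_{2\delta L}(y)}|\nabla(\phi-\phi')|^2\Big).
\]
By Markov's inequality, we can choose $\phi'$ with $\EE^{\phi'}u^2\leq3\|F\|_{\delta L}^2$ and with energy at most $C$ in $B_{2\delta L}(y)$. Since $|\nabla\phi|^2$ is subharmonic, its integral over this disc is at most $C\delta^2$ times its integral over $\sB^{0.3L}$. It remains to take $\delta$ small.
\end{proof}

An \emph{activity} $K$ assigns to each polymer $X$, in the plane or in a torus $\TT_N$ with $N\geq100$, a functional $K(X)$ determined by the field in $X^{0.4}$. We require that $K$ commute with lattice translations and with rotation by $\pi/2$, and that a torus polymer which lifts to the plane have the activity of its lift. The restriction of $K$ to the plane is denoted by $K^{\mathrm{pl}}$. For a large constant $A$, put
\[
\|K\|=\sup_XA^{|X|}\|K(X)\|_X.
\]
We extend $K$ to all finite unions of squares by multiplying over components, with $K(\emptyset)=1$. For real $\tau$, define
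\[
\cZ_N(K,\tau)=\EE_N\Big[e^{i\tau N^2\Theta}\sum_{X\subset\TT_N}K(X)e^{i\tau m_X}\Big].
\]
The role of $m_X$ is that, unless $X=\TT_N$, the sum $N^2\Theta+m_X$ depends on the field in $X^{0.4}$ only through $\sys(h)$.

\subsection{The renormalisation step}
Call a polymer \emph{small} if $|X|\leq16$, and \emph{large} otherwise. The functional $\overline K=\sum K(X)/|X|$, summed over small planar polymers containing $\Box$, is invariant under rotation by $\pi/2$. By Lemma \ref{lem:gauss}(1), $\|\overline K\|_{32}\leq C\|K\|/A$. Proposition \ref{prop:expansion} gives
\begin{equation}\label{eq:local}
\overline K=b+\sigma\sV+\lambda\sJ+K^\perp,\qquad|b|+|\sigma|+|\lambda|\leq C\|K\|/A,
\end{equation}
where $b,\sigma,\lambda$ are now linear forms in $K^{\mathrm{pl}}$.

The terms $\lambda\sJ^y$ sum to zero, and we cancel them locally as follows. Write $\sJ^x=\sum_e\sJ^{x,e}$, where $\sJ^{x,e}=-\sJ^{x+e,-e}$ is the flux of $\nabla\varphi$ through the side of $\Box_x$ in the lattice direction $e$. We split the activity of each small polymer into pieces $K(X,y)$, \emph{labelled} by lattice points. If $|X|\geq2$, put $K(X,y)=K(X)/|X|$ for each $\Box_y\subset X$. For single squares, put
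\[
K(\Box_x,x)=K(\Box_x)-\tfrac\lambda2\sJ^x,\qquad K(\Box_x,x+e)=\tfrac\lambda2\sJ^{x,e}.
\]
Then $\|K(X,y)\|_X\leq C\|K\|/A$, and
\begin{equation}\label{eq:pieces}
\sum_yK(X,y)=K(X),\qquad\sum_{X\text{ small}}K(X,y)=b+\sigma\sV^y+(K^\perp)^y.
\end{equation}

The \emph{shadow} of a labelled small polymer is the block containing its label. The shadow of a large polymer $X$ is the union of the blocks containing its squares. It has at most $4+8|X|/L\leq|X|/2$ blocks, since $X$ is covered by a walk visiting at most $2|X|$ squares, and any $L$ consecutive squares of the walk lie in at most four blocks.

A \emph{family} $\cX$ is a finite collection of disjoint polymers, possibly empty, in which the small ones are labelled. We write $K(\cX)$ for the product of the corresponding pieces and activities, $m_\cX$ for the sum of the $m_X$, and $\overline\cX$ for the union of the shadows. With $b'=L^2b$, define, for a union $U$ of blocks,
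\begin{equation}\label{eq:reblock}
\widehat K(U)=(1+b')^{-|U|}\sum_{\cX:\,\overline\cX\subset U}(-b')^{|U|-|\overline\cX|}K(\cX)\,e^{i\tau(m_\cX-m_U)}.
\end{equation}
The $0.4$-neighbourhoods of all the polymers involved lie in $U^{0.2L}$. Hence $\widehat K(U)$ factorises over the components of $U$. For connected $U$ with $|U|\geq2$, put $K'(U)=\widehat K(U)$. For a single block, put
\begin{equation}\label{eq:null}
K'(\sB)=\widehat K(\sB)-\sum_{y\in\sB\cap\ZZ^2}\big(K^\perp-\EE[K^\perp\mid\cG_{\delta L}]\big)^y.
\end{equation}
Scaling space by $1/L$ turns $K'$ into an activity, which we denote by $\cR(K,\tau)$.

\begin{proposition}\label{prop:step}
Fix $L$ large, and let $A$ be large depending on $L$. There are $\ep_0,C_*>0$, depending on $L$ and $A$, such that the following hold when $\|K\|,|\tau|\leq\ep_0$.
\begin{enumerate}
\item With $t=\tau L^2N^2$, we have $\cZ_{LN}(K,\tau)=L^{itQ}(1+b')^{N^2}\cZ_N(\cR(K,\tau),L^2\tau)$.
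\item $\|\cR(K,0)\|\leq\frac14\|K\|+CLA|\sigma|+C_*\|K\|^2$.
\item If $U$ is connected and $|U|\geq2$, then $A^{|U|}\|K'(U)\|_U\leq\frac12\|K\|$.
\item The map $(K^{\mathrm{pl}},\tau)\mapsto\cR(K,\tau)^{\mathrm{pl}}$ is holomorphic in $K^{\mathrm{pl}}$ and jointly $C^2$, with first and second derivatives bounded by $C_*$. Its derivative in $K^{\mathrm{pl}}$ has norm at most $L^2/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
We start with (1). Insert $1=(1+b')-b'$ for each block outside $\overline\cX$. By \eqref{eq:pieces}, this gives
\[
\sum_XK(X)e^{i\tau m_X}=\sum_\cX K(\cX)e^{i\tau m_\cX}=(1+b')^{N^2}\sum_U\widehat K(U)e^{i\tau m_U}
\]
on $\TT_{LN}$. Suppose that the block $\sB$ is a component of $U$, and let $y\in\sB$. The variable $\sys(h)$ is measurable for the translate of $\cG_{\delta L}$ by $y$, since rerouting within a disc preserves homotopy classes. Hence so is $e^{it\Theta+i\tau m_\sB}$, and so are the factors coming from the other components of $U$. By the Markov property, the summand of \eqref{eq:null} has conditional mean zero given this $\sigma$-algebra, also on the torus. We may thus replace $\widehat K$ by $K'$, one component at a time, without changing the expectation. All the products are integrable by \eqref{eq:product} and Lemma \ref{lem:gauss}. Finally, rescaling decreases $\Theta$ by $Q\log L$ and divides $m_U$ by $L^2$. This proves (1).

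We next bound $\widehat K(U)$ for connected $U$ and $\|K\|\leq1/A$. The sum \eqref{eq:reblock} has at most $C_L^{|U|}$ terms. Consider a term with $k\geq1$ factors, each being a polymer or a copy of $-b'$, and let $n_1,\dots,n_k$ be the numbers of blocks that they account for. The $j$th factor has norm at most $C_L\|K\|A^{1-2n_j}$. Since $\sum_jn_j\geq|U|$ and $k\leq C_L|U|$, we get from \eqref{eq:product} and Lemma \ref{lem:gauss}(2) that
\begin{equation}\label{eq:apriori}
A^{|U|}\|\widehat K(U)\|_U\leq(C_L/A)^{|U|}.
\end{equation}
So, for $A$ large, $\cR(\cdot,\tau)$ is a bounded holomorphic map on this ball, uniformly in $\tau$, and it vanishes at $0$. By Cauchy's estimate, it differs from its linear part by at most $C_*\|K\|^2$.

In the linear part, the large polymers contribute at most $\sup_U(C_L/A)^{|U|}\|K\|\leq\|K\|/8$ to the norm. Nothing else contributes when $|U|\geq2$, and this proves (3). For a single block and $\tau=0$, by \eqref{eq:pieces} the remaining linear terms add up to
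\[
\sigma\sum_y\sV^y+\sum_y\EE[K^\perp\mid\cG_{\delta L}]^y.
\]
By Lemma \ref{lem:block} and Proposition \ref{prop:expansion}, $A$ times the $\|\cdot\|_\sB$-norm of this is at most $CLA|\sigma|+CL^{-c}\|K\|$. This proves (2) for large $L$. By \eqref{eq:local}, it also shows that the derivative in $K$ at $(0,0)$ has norm at most $CL\leq L^2/4$.

Finally, in the plane, $m_\cX-m_U$ is determined by the field outside the $0.4$-neighbourhoods of the polymers of $\cX$. Under $\EE_U$ it is a centred Gaussian of variance at most $C_L|U|^2$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:gauss}(2), the bound \eqref{eq:apriori} therefore also holds for the first three derivatives in $\tau$. Together with Cauchy's estimates in $K^{\mathrm{pl}}$, this proves (4) for small $\ep_0$.
\end{proof}

\subsection{Conservation of the stiffness}
The only term in Proposition \ref{prop:step}(2) which does not contract is the one containing $\sigma$. We control it through the ratio
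\[
\mathcal I_N(K)=\cZ_{2N}(K,0)/\cZ_N(K,0)^4,
\]
which satisfies $\mathcal I_{LN}(K)=\mathcal I_N(\cR(K,0))$ by Proposition \ref{prop:step}(1).

\begin{lemma}\label{lem:stiff}
For $N$ large and $\|K\|$ small depending on $N$,
\[
|\log\mathcal I_N(K)-6\pi\sigma|\leq\big(CN^{-c}A^{-1}+C_NA^{-2}\big)\|K\|+C_N\|K\|^2.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:product} and Lemma \ref{lem:gauss}(1), $\log\cZ_N(K,0)$ equals $N^2\EE_N\overline K$ up to an error $C_N(A^{-2}\|K\|+\|K\|^2)$. We evaluate this using \eqref{eq:local}. We have $\EE_N\sJ=0$. By Parseval's identity, with $k$ ranging over $(2\pi/N)\ZZ^2$,
\[
N^2\EE_N\sV=2\pi\sum_{k\neq0}\hat\eta(k)^2-2\pi N^2\int\eta^2=-2\pi.
\]
Lemma \ref{lem:block}(2) and Lemma \ref{lem:gauss}(1), rescaled to a square of side $N/2$, give $\EE_N|F|\leq C\|F\|_{\delta N/2}$. With $F=\EE[K^\perp\mid\cG_{\delta N/2}]$, this shows that $|\EE_NK^\perp|\leq CN^{-2-c}\|K\|/A$. So $\log\cZ_N(K,0)=N^2b-2\pi\sigma$ up to the stated errors, and the same holds with $2N$ in place of $N$.
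\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:char}]
Fix $L$ as in Proposition \ref{prop:step}. By part (2) of that proposition and Lemma \ref{lem:stiff}, we can choose first $N_0$ and then $A$ so large that, for small $\|K\|$,
\begin{equation}\label{eq:contract}
\|\cR(K,0)\|\leq\tfrac12\|K\|+C_*|\log\mathcal I_{N_0}(K)|.
\end{equation}
From now on, constants may depend on $L$, $N_0$ and $A$.

For small complex $s$ and real $\tau$, define the initial activity $K^{(0)}(s,\tau)$ by
\[
X\mapsto e^{-i\tau m_X}\prod_{\Box_y\subset X}\Big(\exp\Big(s\int_{\Box_y}|\nabla\varphi|^2\Big)-1\Big).
\]
We have $|e^{sx}-1|\leq C|s|e^{\kappa x/2}$ for $x\geq0$. By Lemma \ref{lem:gauss}(3), $\|K^{(0)}\|\leq C|s|$ and $K^{(0)}$ is holomorphic in $s$. As in the proof of Proposition \ref{prop:step}(4), its planar part is $C^2$ in $\tau$ with bounded derivatives. By construction,
\begin{equation}\label{eq:initial}
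\cZ_N(K^{(0)}(s,\tau),\tau)=\EE_N\Big[e^{i\tau N^2\Theta}\exp\Big(s\int_{\TT_N}|\nabla\varphi|^2\Big)\Big].
\end{equation}
At $\tau=0$ this equals $\prod_{k\neq0}(1-4\pi s\hat\eta(k)^2)^{-1/2}$. By Poisson summation, its logarithm is $N^2$ times a function of $s$, plus an error $O(|s|)$ which is uniform in $N$. Hence $\mathcal I_N(K^{(0)}(s,0))=1+O(|s|)$, uniformly in $N$.

Define recursively
\[
K^{(j+1)}(s,\tau)=\cR\big(K^{(j)}(s,L^{-2}\tau),L^{-2}\tau\big).
\]
At $\tau=0$, we have $\mathcal I_{N_0}(K^{(j)})=\mathcal I_{N_0L^j}(K^{(0)})=1+O(|s|)$. By \eqref{eq:contract} and induction, $\|K^{(j)}(s,0)\|\leq C|s|$ for all $j$ when $s$ is small.

For $\tau$ in a small fixed interval, let $u_j$ and $u_j'$ be the suprema of the norms of the first and second $\tau$-derivatives of the planar part of $K^{(j)}$. As long as $\|K^{(j)}\|\leq\ep_0$, Proposition \ref{prop:step}(4) gives
\[
u_{j+1}\leq\tfrac12u_j+C_*,\qquad u_{j+1}'\leq\tfrac12u_j'+C_*(1+u_j)^2.
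\]
So these are bounded uniformly in $j$, and the planar part of $K^{(j+1)}$ has norm at most $C(|s|+|\tau|)$. A torus polymer which does not lift has more than one square, so Proposition \ref{prop:step}(3) extends this bound to all of $K^{(j+1)}$. By induction, for small $s$ and $\tau$, the recursion is defined for all $j$ and satisfies $\|K^{(j)}(s,\tau)\|\leq C(|s|+|\tau|)$. Moreover, the functions
\[
e_j(s,\tau)=\log\big(1+L^2b(K^{(j)}(s,\tau))\big)
\]
are holomorphic in $s$, and their first two derivatives in $\tau$ are uniformly bounded.

Now let $N_j'=N_0L^{n-j}$ and $\tau_j=t/(N_j')^2$. Applying Proposition \ref{prop:step}(1) $n$ times to \eqref{eq:initial}, we obtain for real $s$,
\[
\EE_{N,s}[e^{it\Theta}]=L^{itQn}\exp\Big(\sum_{j<n}(N'_{j+1})^2\big(e_j(s,\tau_j)-e_j(s,0)\big)\Big)\frac{\cZ_{N_0}(K^{(n)}(s,\tau_n),\tau_n)}{\cZ_{N_0}(K^{(n)}(s,0),0)}.
\]
The last ratio is $\EE_{N_0}[e^{it\Theta}]+O(|s|+|t|)$, which tends to $1$ as $s,t\to0$, uniformly in $n$. Set
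\[
\theta_n(s)=nQ\log L-iL^{-2}\sum_{j<n}\partial_\tau e_j(s,0).
\]
This function is holomorphic and bounded by $Cn$. By Taylor's theorem, the product of the first two factors above is $e^{it\theta_n(s)}$ times the exponential of $O(t^2\sum_j(N_j')^{-2})=O(t^2)$. Taking $s_0$ and $t_0$ small completes the proof.
\end{proof}

\begin{thebibliography}{DFGPS20}
\small
\bibitem[BK25]{BK25} M.~Bhatia and K.~Kavvadias, \emph{Strong confluence of geodesics in Liouville quantum gravity}, arXiv:2512.09219.
\bibitem[BK26]{BK26} M.~Bhatia and K.~Kavvadias, \emph{Uniformity of extremal behaviour along geodesics in Liouville quantum gravity}, arXiv:2608.22693.
\bibitem[BP]{BP} N.~Berestycki and E.~Powell, \emph{Gaussian free field and Liouville quantum gravity}, Cambridge University Press, 2025.
\bibitem[Bry09]{Bry09} D.~Brydges, \emph{Lectures on the renormalisation group}, in Statistical Mechanics, IAS/Park City Math. Ser. 16, 2009.
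\bibitem[BuK89]{BuK89} R.~Burton and M.~Keane, \emph{Density and uniqueness in percolation}, Comm. Math. Phys. 121 (1989).
\bibitem[BY90]{BY90} D.~Brydges and H.-T.~Yau, \emph{Grad $\phi$ perturbations of massless Gaussian fields}, Comm. Math. Phys. 129 (1990).
\bibitem[CC26]{CC26} C.~Cardoso-Perell\'o and A.~Contreras-Hip, \emph{Improved bounds for the Hausdorff dimension of Liouville quantum gravity}, arXiv:2612.08222.
\bibitem[DDDF20]{DDDF20} J.~Ding, J.~Dub\'edat, A.~Dunlap and H.~Falconet, \emph{Tightness of Liouville first passage percolation for $\gamma\in(0,2)$}, Publ. Math. IH\'ES 132 (2020).
\bibitem[DDG21]{DDG21} J.~Ding, J.~Dub\'edat and E.~Gwynne, \emph{Introduction to the Liouville quantum gravity metric}, Proc. ICM 2022, Vol.~6, 4212--4244.
\bibitem[DFGPS20]{DFGPS20} J.~Dub\'edat, H.~Falconet, E.~Gwynne, J.~Pfeffer and X.~Sun, \emph{Weak LQG metrics and Liouville first passage percolation}, Probab. Theory Related Fields 178 (2020).
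\bibitem[DG20]{DG20} J.~Ding and E.~Gwynne, \emph{The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds}, Comm. Math. Phys. 374 (2020).
\bibitem[DGo19]{DGo19} J.~Ding and S.~Goswami, \emph{Upper bounds on Liouville first-passage percolation and Watabiki's prediction}, Comm. Pure Appl. Math. 72 (2019).
\bibitem[GM20]{GM20} E.~Gwynne and J.~Miller, \emph{Confluence of geodesics in Liouville quantum gravity for $\gamma\in(0,2)$}, Ann. Probab. 48 (2020).
\bibitem[GM21]{GM21} E.~Gwynne and J.~Miller, \emph{Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$}, Invent. Math. 223 (2021).
\bibitem[GP19]{GP19} E.~Gwynne and J.~Pfeffer, \emph{Bounds for distances and geodesic dimension in Liouville first passage percolation}, Electron. Commun. Probab. 24 (2019).
\bibitem[GP22]{GP22} E.~Gwynne and J.~Pfeffer, \emph{KPZ formulas for the Liouville quantum gravity metric}, Trans. Amer. Math. Soc. 375 (2022).
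\bibitem[MQ18]{MQ18} J.~Miller and W.~Qian, \emph{The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions}, Probab. Theory Related Fields 177 (2020).
\bibitem[MQ20]{MQ20} J.~Miller and W.~Qian, \emph{Geodesics in the Brownian map: strong confluence and geometric structure}, arXiv:2008.02242.
\bibitem[Nel73]{Nel73} E.~Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12 (1973).
\bibitem[Wat93]{Wat93} Y.~Watabiki, \emph{Analytic study of fractal structure of quantized surface in two-dimensional quantum gravity}, Progr. Theoret. Phys. Suppl. 114 (1993).
\end{thebibliography}

\end{document}
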